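\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Non-integral Cowling--Haagerup constants]{Non-integral Cowling--Haagerup constants from the $q$-deformations of $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\tl}{\triangleright}

\begin{document}

\begin{abstract}
We compute the Cowling--Haagerup constants of De Commer's $q$-deformations of $\mathrm{Sp}(n,1)$ and $F_{4(-20)}$. They are equal to $[2n-1]_q$ and $[7]_q[9]_q/[3]_q$, so they vary continuously with $q$ and tend to the classical values $2n-1$ and $21$. It follows that every real number greater than $3$ is the Cowling--Haagerup constant of an irreducible quasi-regular inclusion of $\mathrm{II}_1$ factors. The proof treats the quantized compact symmetric space as the Iwasawa subgroup $AN$ and follows the spherical functions out of the unitary range.
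\end{abstract}

\maketitle

\section*{Introduction}

A locally compact group $G$ is weakly amenable if the constant function $1$ is a limit, uniformly on compact sets, of compactly supported multipliers of the Fourier algebra whose completely bounded norms remain bounded. The best possible bound is the Cowling--Haagerup constant $\Lambda(G)$. Cowling and Haagerup \cite{CH} proved that
$$\Lambda(\mathrm{Sp}(n,1))=2n-1,\qquad \Lambda(F_{4(-20)})=21,$$
and used this to distinguish the von Neumann algebras of lattices. The invariant has since been extended to quantum groups \cite{Brannan,DFY}, and to subfactors, tensor categories and quasi-regular inclusions \cite{Brothier,PV}. Nothing in its definition forces it to be an integer. However, to our knowledge, every finite value determined so far in any of these settings is an odd integer, and those different from $1$ all come from the two computations above.

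We show that non-integral values do occur. For $0<q<1$, De Commer \cite{DC} has deformed the convolution algebras of any real semisimple group $G$, with maximal compact subgroup $K$ and compact form $U$. The deformed Hecke algebra is built from the quantized function algebra $\mathcal O_q(K\backslash U)$ and from Letzter's quantization of $K$. In real rank one, the double coset space $K\backslash G/K$ turns into the discrete set $\mathbb N$. A finitely supported function on it defines a completely bounded multiplier, and we let $\Lambda_q(G)$ be the best bound for approximating $1$ by such functions (Definition \ref{constant}). We write $[k]_q=(q^k-q^{-k})/(q-q^{-1})$.

\begin{theoremA}
For all $0<q<1$ and $n\geq 2$,
$$\Lambda_q(\mathrm{Sp}(n,1))=[2n-1]_q,\qquad \Lambda_q(F_{4(-20)})=\frac{[7]_q[9]_q}{[3]_q}.$$
\end{theoremA}

These numbers are also invariants of inclusions of finite factors. Let $\Lambda(\mathcal S,\mathcal T)$ be the Cowling--Haagerup constant of a quasi-regular inclusion $\mathcal T\subset\mathcal S$, in the sense of Popa and Vaes \cite{PV}.

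\begin{theoremB}
For every real number $c>3$, there is an irreducible quasi-regular inclusion of $\mathrm{II}_1$ factors $\mathcal T\subset\mathcal S$ such that $\Lambda(\mathcal S,\mathcal T)=c$.
\end{theoremB}

Our starting point is the approach to quantum $\mathrm{SL}(2,\mathbb R)$ taken by Gaudillot-Estrada \cite{GE}. There, the algebra $\mathcal O_q(K\backslash U)$ is systematically used as the $AN$ part of the Iwasawa decomposition, and the unitary theory is placed inside a family depending on a complex parameter, which is read off from the abelianization. We apply this idea to a question of analysis. Classically, the completely bounded norm of a $K$-bi-invariant function is the Fourier--Stieltjes norm of its restriction to $AN$. Its deformed counterpart is therefore the norm of a functional on $\mathcal O_q(K\backslash U)$. We show that this norm is carried by a subalgebra with three generators, whose relations are close to those of the algebra used in \cite{GE}. On this subalgebra the non-unitary spherical functions can be diagonalized. As they approach the trivial character, their mass concentrates on two blocks for $\mathrm{Sp}(n,1)$, and on four blocks for $F_{4(-20)}$, with alternating signs. The constant is the total variation of this limit.

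We do not obtain a group, or a single von Neumann algebra, with a non-integral constant. We also leave open whether values in $(1,3)$ occur.

\subsection*{Related works.}
The reduction to $AN$ and the use of spherical functions near the trivial representation are due to Cowling and Haagerup \cite{CH}, following \cite{dCH}. Our lower bound is obtained differently, by analytic continuation across the trivial character. On the quantum side, the closest result is that of De Commer, Freslon and Yamashita \cite{DFY}, which gives the constant $1$ for the deformation of $\mathrm{SL}(2,\mathbb C)$. Like them, we pass from a holomorphic family of multipliers to finitely supported ones by an argument going back to \cite{PS}.

The fact that quantum zonal spherical functions in rank one are Askey--Wilson polynomials is not new: see \cite{Koo} for $\mathrm{SU}(2)$ and \cite{Sugitani} for Grassmannians. We derive it again because we need the precise relation with our generators. Koelink and Verding \cite{KV} studied the Haar state of quantum $\mathrm{SU}(2)$ through Poisson kernels of Al-Salam--Chihara polynomials, which also appear here. De Commer \cite{DCmeasure} described the von Neumann algebras and invariant states of quantum symmetric spaces in general. The special formula that we need is proved directly, by the summation technique of Aomoto and Kadell \cite{Aomoto,Kadell}.

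\subsection*{Structure of the paper}
Section 1 introduces the multipliers and reduces their norms to norms of functionals. The three-generator subalgebra is constructed in Section 2. Sections 3 and 4 determine the zonal polynomials and the Haar state on it. In Section 5 we compute the norms of the non-unitary spherical functions. Theorems A and B are proved in Sections 6 and 7.

\section{Multipliers of the deformed groups}

This section fixes the setting and defines the constant $\Lambda_q(G)$. We refer to \cite{NT} for compact quantum groups and to \cite{DC} for the deformation of $G$.

\subsection*{Conventions and notations}
Throughout, $0<q<1$, $p=q^2$ and $\mathbb N=\{0,1,\dots\}$. We abbreviate $[k]=[k]_q$ and $\{k\}=q^k+q^{-k}$. Pochhammer symbols are in base $p$:
$$(z)_m=\prod_{i=0}^{m-1}(1-zp^i),\qquad (z,z')_m=(z)_m(z')_m,\qquad (zy^{\pm1})_m=(zy,z/y)_m.$$
Inner products are linear in the second variable.

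The group $G$ is $\mathrm{Sp}(n,1)$ with $n\geq2$, or $F_{4(-20)}$. Its compact form $U$ is of type $C_{n+1}$ or $F_4$. We normalize the invariant form so that short roots have square length $2$. Let $\lambda$ be the highest short root, which is a fundamental weight, and let $\rho$ be the half-sum of the positive roots. We put $(k_1,k_2)=(1,n-1)$ in the first case and $(k_1,k_2)=(3,2)$ in the second one. Then $(\rho,\lambda)=2k_1+2k_2+1$. We set
$$u=p^{k_1},\qquad v=p^{k_2},\qquad \tau=q^{(\rho,\lambda)}=quv,\qquad t=\tau^2.$$

The Hopf $*$-algebra $U_q(\mathfrak u)$ has generators $E_i,F_i,L_\mu$, where $L_\mu$ acts by $q^{(\mu,\nu)}$ on vectors of weight $\nu$, and $\Delta(E_i)=E_i\otimes1+L_{\alpha_i}\otimes E_i$, $E_i^*=F_iL_{\alpha_i}$. Let $V_\mu$ be its irreducible unitary module of highest weight $\mu$. The matrix coefficients $c_{\xi,\eta}=\langle\xi,\,\cdot\,\eta\rangle$ span the Hopf $*$-algebra $\mathcal O_q(U)$, on which $U_q(\mathfrak u)$ acts by $Z\tl c_{\xi,\eta}=c_{\xi,Z\eta}$. Weights of elements of $\mathcal O_q(U)$ refer to this action. We denote by $\epsilon$ the counit and by $h$ the Haar state. For vectors of $V_\mu$, the orthogonality relations read
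\begin{equation}\label{schur}
h(c_{\xi,\eta}^*c_{\xi',\eta'})=\frac{\langle\xi',L_{2\rho}\xi\rangle\langle\eta,\eta'\rangle}{\dim_qV_\mu},\qquad
h(c_{\xi',\eta'}c_{\xi,\eta}^*)=\frac{\langle\xi',\xi\rangle\langle\eta,L_{-2\rho}\eta'\rangle}{\dim_qV_\mu}.
\end{equation}

\subsection*{The quantized symmetric space}
Let $U_q(\mathfrak k)\subset U_q(\mathfrak u)$ be Letzter's left coideal $*$-subalgebra. We use two of its standard properties \cite{Let99,Let00}; see \cite{DCM,DC} for real values of $q$.
\begin{enumerate}[label=(K\arabic*)]
\item It contains the Hopf $*$-subalgebra $U_q(\mathfrak m)$ generated by the $E_i,F_i,L_{\pm\alpha_i}$ with $(\alpha_i,\lambda)=0$.
\item The module $V_\mu$ has a non-zero $U_q(\mathfrak k)$-invariant vector if and only if $\mu=l\lambda$ with $l\in\mathbb N$. This vector is unique up to a scalar, and it is not orthogonal to the highest weight vector.
\end{enumerate}
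Fix an invariant unit vector $\xi_l\in V_{l\lambda}$ and put $d_l=\dim_qV_{l\lambda}$. Then
$$B=\mathcal O_q(K\backslash U)=\bigoplus_{l\in\mathbb N}B_l,\qquad B_l=\{c_{\xi_l,\eta}:\eta\in V_{l\lambda}\},$$
is a $*$-subalgebra of $\mathcal O_q(U)$, and $\Delta(B_l)\subset B_l\otimes\mathcal O_q(U)$. Since $V_{l\lambda}$ is self-dual, $B_l^*=B_l$. We write $\pr_l$ for the projection onto $B_l$, and $\mathcal N$ for the weak closure of $B$ on the GNS space $L^2(U_q)$ of $h$.

\begin{lemma}\label{kms}
We have $\langle\xi_l,L_{2\rho}\xi_l\rangle=1$ for all $l$, and $h(bb')=h(b'(L_{-2\rho}\tl b))$ for all $b,b'\in B$.
\end{lemma}

\begin{proof}
Let $\kappa=\langle\xi_l,L_{2\rho}\xi_l\rangle>0$. By \eqref{schur}, $\kappa\,h(bb')=h(b'(L_{-2\rho}\tl b))$ for $b,b'\in B_l$. Applying this twice and using the invariance of $h$, we get $\kappa^2=1$. If $b$ and $b'$ lie in different components, both sides vanish.
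\end{proof}

\begin{proposition}\label{zonal}
The elements $\zeta_l=c_{\xi_l,L_\rho\xi_l}$ are self-adjoint and span a subalgebra of $B$. Moreover,
\begin{equation}\label{duality}
h(\zeta_l\zeta_{l'})=\delta_{l,l'}d_l^{-1},\qquad \epsilon(\pr_lb)=d_l\,h((L_\rho\tl\zeta_l)b)\quad(b\in B).
\end{equation}
\end{proposition}

\begin{proof}
Let $z_l=c_{\xi_l,\xi_l}$. These elements span the $U_q(\mathfrak k)$-invariants of $B$ for the action $\tl$. This is a subalgebra because $U_q(\mathfrak k)$ is a coideal. So is its image under the automorphism $L_\rho\tl$, which is the span of the $\zeta_l$.

By \eqref{schur} and Lemma \ref{kms}, $\epsilon(\pr_lb)=d_lh(z_l^*b)$. This functional is hermitian, so
$$h(z_l^*b)=h(bz_l)=h((L_{2\rho}\tl z_l)b).$$
Hence $z_l^*=L_{2\rho}\tl z_l=L_\rho\tl\zeta_l$. This gives the second formula, and also $\zeta_l^*=L_{-\rho}\tl z_l^*=\zeta_l$. Finally,
$$h(\zeta_l^2)=h((L_\rho\tl\zeta_l)^2)=d_l^{-1}\epsilon(L_\rho\tl\zeta_l)=d_l^{-1}.\qedhere$$
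\end{proof}

\subsection*{The constant}
For a finitely supported function $\varphi:\mathbb N\to\mathbb C$, we put
$$M_\varphi=\sum_l\varphi(l)\pr_l,\qquad \omega_\varphi=\epsilon\circ M_\varphi,\qquad f_\varphi=\sum_ld_l\varphi(l)\zeta_l.$$
By \eqref{duality},
\begin{equation}\label{omega}
\omega_\varphi(b)=h((L_\rho\tl f_\varphi)b),
\end{equation}
so $\omega_\varphi$ belongs to the predual $\mathcal N_*$.

The deformed Hecke algebra $R_q(\mathfrak g,K)$ is spanned by the products $bZ$, with $b\in B$ and $Z$ in the Hecke algebra $R_q(K)$ of $U_q(\mathfrak k)$. It acts faithfully on $L^2(U_q)$, where $b$ acts by multiplication and $Z$ by $\tl$ \cite[\S3]{DC}. Let $W^*_q(G)$ be its weak closure, which contains $\mathcal N$.

\begin{proposition}\label{cbnorm}
The map $bZ\mapsto M_\varphi(b)Z$ extends to a normal completely bounded map on $W^*_q(G)$. Its completely bounded norm, and that of its restriction $M_\varphi$ to $\mathcal N$, are both equal to $\|\omega_\varphi\|$. In particular, $\|\varphi\|_\infty\leq\|\omega_\varphi\|$.
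\end{proposition}

\begin{proof}
The unitary $W:c\otimes c'\mapsto\Delta(c')(c\otimes1)$ satisfies $W(1\otimes b)W^*=\Delta(b)$ and commutes with $1\otimes Z$. The required extension is therefore $z\mapsto(\omega_\varphi\otimes\id)(W(1\otimes z)W^*)$, whose completely bounded norm is at most $\|\omega_\varphi\|$. Conversely, $U_q$ is coamenable \cite[\S2.7]{NT}, so $\epsilon$ has norm $1$ on $B$. By Kaplansky's density theorem, $\|\omega_\varphi\|\leq\|M_\varphi\|$. The last assertion holds because each $\varphi(l)$ is an eigenvalue of $M_\varphi$.
\end{proof}

\begin{definition}\label{constant}
The Cowling--Haagerup constant $\Lambda_q(G)$ is the infimum of the numbers $\sup_i\|M_{\varphi_i}\|_{\cb}$, taken over all nets of finitely supported functions $\varphi_i:\mathbb N\to\mathbb C$ which converge pointwise to $1$.
\end{definition}

For a classical group, averaging over $K$ shows that bi-invariant multipliers suffice to compute $\Lambda(G)$, and Proposition \ref{cbnorm} corresponds to \cite[Proposition 1.6]{CH}. Since $B$ is multiplicity free, $\Lambda_q(G)$ is also the best constant for approximating the identity of $\mathcal N$ by normal, $U_q$-equivariant maps of finite rank. In this form it is the analogue of the central constant of \cite{DFY}.

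\section{A subalgebra with three generators}

We now isolate the part of $B$ that the functionals $\omega_\varphi$ depend on. No presentation of $B$ is needed for this: the relations are forced by the braiding on $V_\lambda\otimes V_\lambda$.

By (K2), there is a unique highest weight vector $a\in B_1$ with $\epsilon(a)=1$. We define a self-adjoint element $e\in B$ of weight $0$ by
\begin{equation}\label{rel1}
aa^*-p^2a^*a=1-p^2-p(1-p)e.
\end{equation}
Note that $\epsilon(e)=0$.

\begin{proposition}\label{relations}
We have $e\in B_0+B_1$ and
\begin{equation}\label{rel2}
ae=p\,ea.
\end{equation}
The algebra spanned by the $\zeta_l$ is generated by $1$ and the self-adjoint element
$$x=a+a^*-qe.$$
More precisely, $\zeta_l=\Phi_l(x)$ for a polynomial $\Phi_l$ of degree $l$.
\end{proposition}

\begin{proof}
We first recall two facts on $V_\lambda$, which are read off from the classical branching rules. In type $C_{n+1}$, $V_\lambda$ is the traceless part of $\Lambda^2\mathbb C^{2n+2}$ and $\mathfrak m=\mathfrak{sl}_2\oplus\mathfrak{sp}_{2n-2}$. In type $F_4$, it has dimension $26=1+8+(7+1)+8+1$ and $\mathfrak m=\mathfrak{so}_7$. In both cases:
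\begin{itemize}
\item the $U_q(\mathfrak m)$-invariants of $V_\lambda$ are spanned by three vectors, of weights $\lambda$, $0$ and $-\lambda$;
\item $V_\lambda$ occurs exactly once in $V_\lambda\otimes V_\lambda$, and classically it lies in the symmetric square.
\end{itemize}
The $U_q(\mathfrak m)$-invariants of $B$ form a $*$-subalgebra. Those of $B_1$ have a basis $a,b_0,a^*$, with $b_0$ self-adjoint of weight $0$.

The braiding of $B_1\otimes B_1$ maps $a\otimes b$ to $q^{-(\lambda,\mu)}b\otimes a$ if $b$ has weight $\mu$. On a component $V_\nu$ of multiplicity one, it acts by
$$\pm q^{(\lambda,\lambda+2\rho)-(\nu,\nu+2\rho)/2},$$
with the sign $+$ when $V_\nu$ classically lies in the symmetric square \cite[\S2]{LR}. This eigenvalue is $\chi_2=p^{-1}$ for $\nu=2\lambda$ and $\chi_1=q\tau$ for $\nu=\lambda$. The multiplication $B_1\otimes B_1\to B_0+B_1+B_2$ is equivariant, so
\begin{equation}\label{braid}
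\pr_j(ba)=\chi_j\,q^{(\lambda,\mu)}\pr_j(ab)\qquad(j=1,2).
\end{equation}

Take $j=2$. For $b=a^*$, we get $\pr_2(e)=0$, hence $e\in\mathbb C1+\mathbb Cb_0$. For $b=b_0$, we see that $ab_0-pb_0a$ is a multiple of $a$. Applying $\epsilon$ determines the coefficient:
$$ab_0-pb_0a=(1-p)\epsilon(b_0)a.$$
It follows that $ae-pea=(1-p)\epsilon(e)a=0$.

Now take $j=1$. Combined with the last display and with \eqref{rel1}, formula \eqref{braid} yields
\begin{gather*}
(1-pq\tau)\,\pr_1(ab_0)=(1-p)\epsilon(b_0)a,\\
(1-pq\tau)\,\pr_1(a^*a)=-q\tau(1-p)\,\pr_1(e).
\end{gather*}
Each of these computes $h(a^*ab_0)$. Comparing the results, we find
\begin{equation}\label{frob}
\epsilon(b_0)h(a^*a)=-q\tau\,h(eb_0).
\end{equation}

Since $L_\rho$ normalizes $U_q(\mathfrak m)$, the element $\zeta_1$ is $U_q(\mathfrak m)$-invariant. Write $\zeta_1=\alpha a+\bar\alpha a^*+\beta b_0$. Taking $b=a$ and $b=b_0$ in \eqref{duality}, we obtain
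$$\bar\alpha\,d_1h(a^*a)=\tau,\qquad \beta\,d_1h(b_0^2)=\epsilon(b_0).$$
Thus $\alpha>0$, and \eqref{frob} becomes $\beta h(b_0^2)=-q\alpha\,h(eb_0)$. This means that $\beta b_0=-q\alpha\,\pr_1(e)$, so $\zeta_1=\alpha(x+qh(e))$.

By Proposition \ref{zonal}, $x^l$ is then a combination of $\zeta_0,\dots,\zeta_l$. Its component of weight $l\lambda$ is $a^l\neq0$, so the coefficient of $\zeta_l$ is non-zero.
\end{proof}

An induction on $l\geq1$ using \eqref{rel1} and \eqref{rel2} gives
\begin{equation}\label{rel3}
a^la^*-p^{2l}a^*a^l=a^{l-1}\big(1-p^{2l}-p(1-p^l)e\big).
\end{equation}
From now on, we identify $f_\varphi$ with the polynomial $\sum_ld_l\varphi(l)\Phi_l$. Every polynomial is of this form.

\begin{remark}
The assignment $a\mapsto y$, $a^*\mapsto y^{-1}$, $e\mapsto0$ respects \eqref{rel1} and \eqref{rel2}, and it sends $x$ to $y+y^{-1}$. This is the analogue of the abelianization map behind the Harish-Chandra isomorphism of \cite{GE}. The variable $y$ will be our spectral parameter. The trivial character corresponds to the $\rho$-shifted value $y=\tau$.
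\end{remark}

\section{The zonal polynomials}

The polynomials $\Phi_l$ can be recovered from the relations and from the quantum dimensions $d_l$. The same computation provides a sequence of moments of $h$, which will be used in the next section.

The element $a^l$ is a highest weight vector of $B_l$. The product $a^le$ lies in $B_0+\dots+B_{l+1}$ and has weight $l\lambda$. Hence there is a scalar $\gamma_l$ such that
\begin{equation}\label{defgamma}
a^le-\gamma_la^l\in B_{l+1}.
\end{equation}

\begin{theorem}\label{AW}
We have
\begin{equation}\label{gamma}
\gamma_l=\frac{p^l(1+u)(1-v)}{1-uvp^{l+1}}.
\end{equation}
Let $X_0=\tau+\tau^{-1}$. Then $\Phi_l(X_0)=1$ for all $l$. The spectral measure of $x$ with respect to $h$ is the probability measure on $[-2,2]$ given, for $X=y+y^{-1}$ and $y=e^{i\vartheta}$, by
\begin{equation}\label{mu}
d\mu(X)=\mathrm{const}\cdot\frac{(y^2,y^{-2})_\infty\,d\vartheta}{(\tau y^{\pm1},-qy^{\pm1},-quy^{\pm1},qvy^{\pm1})_\infty}\qquad(0\leq\vartheta\leq\pi).
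\end{equation}
\end{theorem}

\begin{proof}
For finitely supported $\varphi$, define $J\varphi$ by $f_{J\varphi}=xf_\varphi=f_\varphi x$. Put
$$\tilde x=L_\rho\tl x=\tau a+\tau^{-1}a^*-qe.$$
Since $L_{-2\rho}\tl\tilde x=\tilde x^*$, formula \eqref{omega} and Lemma \ref{kms} give
$$\omega_{J\varphi}(b)=\omega_\varphi(\tilde xb)=\omega_\varphi(b\tilde x^*).$$
Take $b=a^l$, so that the left-hand side is $(J\varphi)(l)$. We subtract $tp^{2l}$ times the first expression from the second one and use \eqref{rel2} and \eqref{rel3}. The result is
\begin{align*}
(1-tp^{2l})(J\varphi)(l)={}&\tau^{-1}(1-t^2p^{2l})\varphi(l+1)-q(1-tp^l)\,\omega_\varphi(a^le)\\
&+\tau(1-p^{2l})\varphi(l-1)-\tau p(1-p^l)\,\omega_\varphi(a^{l-1}e),
\end{align*}
where the second line is absent for $l=0$. By \eqref{defgamma}, $\omega_\varphi(a^le)=\gamma_l(\varphi(l)-\varphi(l+1))$. Therefore
$$(J\varphi)(l)=A_l\varphi(l+1)+(X_0-A_l-C_l)\varphi(l)+C_l\varphi(l-1),$$
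with $C_0=0$ and
$$A_l=\frac{(1-tp^l)(1+tp^l+puv\gamma_l)}{\tau(1-tp^{2l})},\qquad C_l=\frac{\tau(1-p^l)(1+p^l-p\gamma_{l-1})}{1-tp^{2l}}.$$
By \eqref{duality}, $h(f_\varphi f_\psi)=\sum_ld_l\varphi(l)\psi(l)$. The operator $J$ is symmetric for this form, which means that
\begin{equation}\label{balance}
d_lA_l=d_{l+1}C_{l+1}.
\end{equation}

We compute $d_{l+1}/d_l$ with Weyl's formula $d_l=\prod_{\alpha>0}[(l\lambda+\rho,\alpha)]/[(\rho,\alpha)]$. On the positive roots which are not orthogonal to $\lambda$, the numbers $(\rho,\alpha)$ are as follows.
\begin{itemize}
\item In type $C_{n+1}$, they are $n+1\pm i$ and $n\pm i$ with $1\leq i\leq n-1$ when $(\lambda,\alpha)=1$, and $2n,2n+1,2n+2$ when $(\lambda,\alpha)=2$.
\item In type $F_4$, they are $1,2,4,5,6,7,9,10$ when $(\lambda,\alpha)=1$, and $6,8,10,11,12,14,16$ when $(\lambda,\alpha)=2$.
\end{itemize}
In both cases the quotient telescopes. With $s=p^{l+1}$, it is
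\begin{equation}\label{dim}
\frac{d_{l+1}}{d_l}=\frac{(1-tp^{2l+2})(1-tp^l)}{t(1-tp^{2l})(1-s)}\cdot\frac{(1+u^2vs)(1-uv^2s)}{(1-us)(1+vs)}.
\end{equation}

Equation \eqref{balance} is affine in $\gamma_l$, with a non-zero leading coefficient. The value \eqref{gamma} satisfies
\begin{gather*}
1+tp^l+puv\gamma_l=\frac{(1+u^2vs)(1-uv^2s)}{1-uvs},\\
1+s-p\gamma_l=\frac{(1-us)(1+vs)}{1-uvs},
\end{gather*}
so by \eqref{dim} it is the unique solution.

By \eqref{balance}, the definition of $J$ translates into
$$X\Phi_l=A_l\Phi_{l+1}+(X_0-A_l-C_l)\Phi_l+C_l\Phi_{l-1},\qquad\Phi_0=1.$$
In particular $\Phi_l(X_0)=1$. With the values just found, this is the recurrence relation of the Askey--Wilson polynomials in the variable $X/2$, in base $p$ and with parameters $(\tau,-q,-qu,qv)$. To match it with \cite[\S14.1]{KLS}, one cancels a factor $1+uvp^{l+1}$ in $A_l$ and a factor $1+uvp^l$ in $C_l$. The four parameters lie in $(-1,1)$, so the unique orthogonality measure is \eqref{mu}. The $\Phi_l(x)$ are orthogonal for $h$, and the last assertion follows.
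\end{proof}

\section{The Haar state}

Let $\mathcal N_0\subset\mathcal N$ be the von Neumann algebra generated by $a$ and $e$. In this section we identify it, together with the restriction of $h$.

Consider the set
$$\mathcal R=\{up^j:j\in\mathbb N\}\cup\{-vp^j:j\in\mathbb N\}\subset(-1,1).$$
For $r\in\mathcal R$, the following operators on $\ell^2(\mathbb N)$ satisfy \eqref{rel1} and \eqref{rel2}:
\begin{equation}\label{pir}
\pi_r(a)\delta_m=\sqrt{(1-p^m)(1-rp^m)}\,\delta_{m-1},\qquad\pi_r(e)\delta_m=(1+r)p^m\delta_m.
\end{equation}
We also introduce the operator $D\delta_m=t^m\delta_m$ and the antisymmetric polynomial
$$\Pi(z_1,z_2)=\prod_{|i|<k_1}(z_1-p^iz_2)\prod_{|i|<k_2}(z_1+p^iz_2).$$
For $r\in\pm p^{\mathbb N}$, the number $\Pi(1,r)$ is positive if $r\in\mathcal R$ and zero otherwise. We put
\begin{equation}\label{weights}
w_r=\mathrm{const}\cdot|r|(1-r)\Pi(1,r),
\end{equation}
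where the constant is chosen so that $\sum_{r\in\mathcal R}w_r\Tr(D)=1$.

\begin{theorem}\label{haar}
Formulas \eqref{pir} define an isomorphism $(\pi_r)_r$ from $\mathcal N_0$ onto $\bigoplus_{r\in\mathcal R}B(\ell^2(\mathbb N))$, and
$$h(b)=\sum_{r\in\mathcal R}w_r\Tr(D\pi_r(b))\qquad(b\in\mathcal N_0).$$
\end{theorem}

The proof rests on one summation identity.

\begin{lemma}\label{aomoto}
Fix $l\in\mathbb N$ and let $Y(z)=(pz)_l$. Then
$$\sum|z_1z_2|\,(z_1-z_2)\,\Pi(z_1,z_2)\,Y(z_1)Y(z_2)\,\big(p^l(z_1+z_2)-\gamma_l\big)=0,$$
where the sum runs over all $z_1\in p^{\mathbb N}$ and $z_2\in\pm p^{\mathbb N}$ with $|z_2|\leq z_1$.
\end{lemma}

\begin{proof}[Proof of the theorem]
Let $\mathcal C$ be the universal $*$-algebra generated by $a$ and $e=e^*$ with the relations \eqref{rel1} and \eqref{rel2}. It is spanned by the monomials $a^{*i}a^le^j$. Both sides of the claimed formula define functionals $\phi$ on $\mathcal C$. They vanish on the monomials with $i\neq l$, and they satisfy $\phi(1)=1$ and $\phi(a^*b)=t\,\phi(ba^*)$. Put $H_{l,j}=\phi(a^{*l}a^le^j)$. Moving one factor $a^*$ to the right and using \eqref{rel3}, we get for $l\geq1$
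\begin{equation}\label{moments}
(1-tp^{2l+j})H_{l,j}=tp^j\big((1-p^{2l})H_{l-1,j}-p(1-p^l)H_{l-1,j+1}\big).
\end{equation}

Both functionals also satisfy $H_{l,1}=\gamma_lH_{l,0}$. For $h$, this follows from \eqref{defgamma}. For the other one, we substitute $z_1=p^{m-l}$ and $z_2=rp^{m-l}$. Then $\pi_r(a^{*l}a^l)$ acts on $\delta_m$ by $Y(z_1)Y(z_2)$ if $m\geq l$ and by $0$ otherwise, and $\pi_r(e)$ acts by $p^l(z_1+z_2)$. The function $|z_1z_2|(z_1-z_2)\Pi(z_1,z_2)$ is homogeneous of degree $2k_1+2k_2+1$, so it is proportional to $w_rt^m$. The identity is thus Lemma \ref{aomoto}.

Together with \eqref{moments} for $j=0$, this identity determines all the $H_{l,0}$. Then \eqref{moments} determines all the $H_{l,j}$, by induction on $j$. The two functionals therefore agree on $\mathcal C$.

Each $\pi_r$ is irreducible, because $\pi_r(e)$ has simple eigenvalues and $\pi_r(a)$ connects its eigenvectors. The $\pi_r$ are pairwise inequivalent, because $\|\pi_r(e)\|=1+r$. Hence the image of $\mathcal C$ is weakly dense in $\bigoplus_rB(\ell^2(\mathbb N))$. The two states are faithful and normal on the respective von Neumann algebras, so the uniqueness of the GNS construction gives the isomorphism.
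\end{proof}

\begin{proof}[Proof of the lemma]
Consider the polynomial
$$\Xi(z_1,z_2)=\Pi(z_1,z_2)(z_1-z_2/u)(z_1+z_2/v)(1-z_2)Y(z_1)Y(z_2).$$
Shifting the indices in the products, we find
$$\Xi(z_1,z_2)-\Xi(z_1,pz_2)=z_2\,\Pi(z_1,z_2)Y(z_1)Y(z_2)\,\Sigma(z_1,z_2),$$
where the polynomial $\Sigma$ is defined by
\begin{align*}
z_2\Sigma(z_1,z_2)={}&(z_1-z_2/u)(z_1+z_2/v)(1-z_2)\\
&-(z_1-uz_2)(z_1+vz_2)(1-p^{l+1}z_2).
\end{align*}

For fixed $z_1$, the sum over $z_2$ of $|z_2|\Pi(z_1,z_2)Y(z_1)Y(z_2)\Sigma(z_1,z_2)$ telescopes to
$$\Xi(z_1,z_1)-\Xi(z_1,-z_1)=0.$$
For fixed $z_2$, the sum over $z_1$ of $z_1\Pi(z_2,z_1)Y(z_1)Y(z_2)\Sigma(z_2,z_1)$ telescopes to
$$\Xi(z_2,1)-\Xi(z_2,p|z_2|)=0.$$
Since $\Pi$ is antisymmetric, both $\Sigma(z_1,z_2)$ and $\Sigma(z_2,z_1)$ have sum zero against $|z_1z_2|\Pi(z_1,z_2)Y(z_1)Y(z_2)$. So does their difference, which is
$$\Big(1+\frac1{uv}\Big)(z_1-z_2)\Big((1+u)(1-v)-(1-uvp^{l+1})(z_1+z_2)\Big).$$
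We conclude with \eqref{gamma}.
\end{proof}

By Lemma \ref{kms}, the modular group of $h|_{\mathcal N}$ multiplies each weight vector by a scalar, so it preserves $\mathcal N_0$. By Takesaki's theorem \cite{Takesaki}, there is an $h$-preserving normal conditional expectation $\mathbb E:\mathcal N\to\mathcal N_0$.

\begin{corollary}\label{density}
Let $x_r=\pi_r(x)$. For all finitely supported $\varphi$ and all $b\in\mathcal N$,
$$\omega_\varphi(b)=\sum_{r\in\mathcal R}w_r\Tr\big(D^{1/2}f_\varphi(x_r)D^{1/2}\,\pi_r(\mathbb Eb)\big).$$
\end{corollary}

\begin{proof}
The element $L_\rho\tl f_\varphi$ lies in $\mathcal N_0$, so $\omega_\varphi=\omega_\varphi\circ\mathbb E$ by \eqref{omega}. For $b=a,a^*,e$ we have $\pi_r(L_\rho\tl b)=D^{-1/2}\pi_r(b)D^{1/2}$ on finitely supported vectors, and the same then holds for $b=f_\varphi$. It remains to apply Theorem \ref{haar}.
\end{proof}

\section{The non-unitary spherical functions}

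The spherical functions are the sequences $l\mapsto\Phi_l(X)$, for $X\in\mathbb C$. We now realize them as normal functionals when $X$ belongs to
$$\mathcal E=\{y+y^{-1}:\tau<|y|\leq1\},$$
which is the interior of the ellipse through $X_0$ with foci $\pm2$. We then study their norms as $X$ tends to $X_0$. Throughout, $X=y+y^{-1}$ with $|y|\leq1$.

\subsection*{Diagonalization}
By \eqref{pir}, $x_r$ is the Jacobi matrix of the Al-Salam--Chihara polynomials $Q_m^r$ in base $p$ with parameters $(-q,-qr)$. We recall from \cite[\S14.8]{KLS} their generating function
\begin{equation}\label{gen}
\sum_{m\in\mathbb N}\frac{Q^r_m(X)}{(p)_m}s^m=\frac{(-qs,-qrs)_\infty}{(sy^{\pm1})_\infty},
\end{equation}
and the fact that the polynomials $\psi_m^r=Q_m^r/\sqrt{(p,pr)_m}$ are orthonormal for the measure
$$\frac{(p,pr)_\infty}{2\pi}\,\frac{(y^2,y^{-2})_\infty\,d\vartheta}{(-qy^{\pm1},-qry^{\pm1})_\infty}.$$
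By \eqref{mu}, this measure is $g_r\,d\mu$, where for a constant $\kappa>0$
\begin{equation}\label{gr}
g_r(X)=\kappa\,(pr)_\infty(\tau y^{\pm1})_\infty\times
\begin{cases}
(qvy^{\pm1})_\infty(-quy^{\pm1})_j&\text{if }r=up^j,\\
(-quy^{\pm1})_\infty(qvy^{\pm1})_j&\text{if }r=-vp^j.
\end{cases}
\end{equation}
The $g_r$ are entire functions of $X$, locally bounded uniformly in $r$.

Let $P_r\in\mathcal N_0$ be the central projection of the block $\pi_r$. Let $\mathcal B\subset\mathcal N_*$ be the norm closure of the space of all $\omega_\varphi$.

\begin{proposition}\label{family}
There is a holomorphic map $\mathcal E\ni X\mapsto\Omega_X\in\mathcal N_*$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For all finitely supported $\varphi$, we have $\omega_\varphi=\int f_\varphi(X)\,\Omega_X\,d\mu(X)$.
\item For $b\in B_l$, we have $\Omega_X(b)=\Phi_l(X)\epsilon(b)$.
\item Each $\Omega_X$ belongs to $\mathcal B$.
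\item For real $X$, we have $\|\Omega_X\|=\sum_r|\nu_r(X)|$, where
$$\nu_r(X)=\Omega_X(P_r)=w_rg_r(X)\sum_{m\in\mathbb N}t^m\psi_m^r(X)^2.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\tau<\theta'<\theta\leq1$. Cauchy's estimates applied to \eqref{gen} give $\psi^r_m(X)=O(\theta'^{-m})$, uniformly in $r$ and in $\theta\leq|y|\leq1$. Hence the column vector $\Psi_r(X)=(\tau^m\psi_m^r(X))_m$ is a holomorphic $\ell^2$-valued function on $\mathcal E$, locally bounded uniformly in $r$. Since $\sum_rw_r<\infty$, we may define
$$\Omega_X(b)=\sum_{r\in\mathcal R}w_rg_r(X)\;\Psi_r(X)^{\mathsf T}\,\pi_r(\mathbb Eb)\,\Psi_r(X).$$

For any polynomial $f$, the $(m,m')$ entry of $f(x_r)$ is $\int f\psi^r_m\psi^r_{m'}g_r\,d\mu$. Thus (i) follows from Corollary \ref{density}.

For $b\in B_l$, we have $\omega_\varphi(b)=\varphi(l)\epsilon(b)=\epsilon(b)\int f_\varphi\Phi_l\,d\mu$. By (i) and the density of polynomials, (ii) holds on $[-2,2]$, and hence on $\mathcal E$.

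Suppose that $b\in\mathcal N$ is annihilated by all the $\omega_\varphi$. By (i), the holomorphic function $X\mapsto\Omega_X(b)$ vanishes on $[-2,2]$, and hence on $\mathcal E$. The Hahn--Banach theorem gives (iii).

Finally, for real $X$ the vectors $\Psi_r(X)$ are real. On each block, $\Omega_X$ is then a real multiple of a vector state, which proves (iv).
\end{proof}

\subsection*{Behaviour at the trivial character}
The series defining $\nu_r$ has poles at $\pm X_0$. The next result shows how they interact with the zeros of $g_r$.

\begin{proposition}\label{boundary}
For real $X<X_0$ close to $X_0$, we have $\nu_r(X)=O(w_r)$ uniformly in $r$ and $X$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item If $r>0$, then $\nu_r(X)\to0$ as $X\uparrow X_0$.
\item If $r=-vp^j$, then $\nu_r$ extends holomorphically to a neighbourhood of $\overline{\mathcal E}$, and
\begin{equation}\label{limit}
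\nu_r(X_0)=\kappa'\,w_r\,\frac{(u^{-1})_j}{(puv^2)_j},
\end{equation}
with $\kappa'$ independent of $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ vary in a thin annulus around the circle $|y|=\tau$. In the disc $|s|\leq|y|/q$, the only singularity of \eqref{gen} is a simple pole at $s=y$. Subtracting the polar part and applying Cauchy's estimates, we get
$$\psi_m^r(X)^2=y^{-2m}\big(\Gamma_r(y)+O(q^m)\big),\qquad\Gamma_r(y)=\frac{(-qy,-qry)_\infty^2}{(p,pr)_\infty(y^2)_\infty^2},$$
uniformly in $y$ and $r$. Consequently, on the part of the annulus where $|y|>\tau$,
$$\nu_r(X)=w_rg_r(X)\Big(\frac{\Gamma_r(y)}{1-\tau^2/y^2}+\Theta_r(y)\Big),$$
where the $\Theta_r$ are holomorphic and uniformly bounded on the whole annulus. Every $g_r$ contains the factor $1-\tau/y$, which gives the uniform bound.

If $r>0$, then $g_r$ also contains the factor $(qv/y)_\infty$. At $y=\tau$ it equals $(p^{-k_1})_\infty=0$. This proves (i).

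If $r=-vp^j$, then $g_r$ contains the factor $(-qu/y)_\infty$. At $y=-\tau$ it equals $(p^{-k_2})_\infty=0$. Both poles $y=\pm\tau$ are thus cancelled, and $\nu_r$ extends across the ellipse. At $y=\tau$ we have $qv/y=u^{-1}$ and $qvy=puv^2$. The factors of $\nu_r(X_0)$ which depend on $j$ are therefore
$$w_r\,(u^{-1},puv^2)_j\,(puv^2p^j)_\infty^2,$$
and \eqref{limit} follows.
\end{proof}

\section{Computation of the constants}

We write $\sigma_j=\nu_r(X_0)$ for $r=-vp^j$. Since $u=p^{k_1}$, formula \eqref{limit} shows that $\sigma_j=0$ for $j>k_1$. We have $\sum_r\nu_r(X)=\Omega_X(1)=1$ on $\mathcal E$. By Propositions \ref{family} and \ref{boundary} and dominated convergence,
\begin{equation}\label{total}
\sum_{j=0}^{k_1}\sigma_j=1,\qquad\lim_{X\uparrow X_0}\|\Omega_X\|=\sum_{j=0}^{k_1}|\sigma_j|.
\end{equation}

\begin{theorem}\label{variation}
We have $\Lambda_q(G)=\sum_{j=0}^{k_1}|\sigma_j|$.
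\end{theorem}

\begin{proof}
For $\omega\in\mathcal B$, put $\hat\omega(l)=\omega(a^l)$. Then $\hat\omega_\varphi=\varphi$, and $\|\hat\omega\|_\infty\leq\|\omega\|$ by Proposition \ref{cbnorm}. Also, $\hat\Omega_X(l)=\Phi_l(X)$ tends to $1$ as $X\uparrow X_0$. Each $\Omega_X$ is a norm limit of functionals $\omega_\varphi$, so \eqref{total} and Proposition \ref{cbnorm} give $\Lambda_q(G)\leq\sum_j|\sigma_j|$.

For the converse, fix $r=-vp^j$. By Proposition \ref{family}(i), for all finitely supported $\varphi$,
$$\omega_\varphi(P_r)=\sum_l\varphi(l)c_r(l),\qquad c_r(l)=d_l\int\Phi_l\,\nu_r\,d\mu.$$
We claim that $c_r$ is summable. The function $\nu_r$ is holomorphic near $\overline{\mathcal E}$. By Bernstein's theorem, there is $\theta<\tau$ such that $\nu_r$ can be approximated on $[-2,2]$, to within $O(\theta^l)$, by polynomials of degree less than $l$. These are orthogonal to $\Phi_l$, whose norm in $L^2(\mu)$ is $d_l^{-1/2}$. Hence $c_r(l)=O(d_l^{1/2}\theta^l)$. Since $d_l=O(\tau^{-2l})$ by \eqref{dim}, the claim follows.

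By continuity, $\omega(P_r)=\sum_l\hat\omega(l)c_r(l)$ for all $\omega\in\mathcal B$. Thus, along any bounded net in $\mathcal B$ for which $\hat\omega$ tends to $1$ pointwise, $\omega(P_r)$ tends to $\sum_lc_r(l)$. This limit does not depend on the net. Taking the net $(\Omega_X)_{X\uparrow X_0}$, we see that it equals $\sigma_j$.

Now let $(\varphi_i)$ be a net as in Definition \ref{constant}, with bounded norms. The projections $P_r$ are mutually orthogonal, so
$$\sup_i\|M_{\varphi_i}\|_{\cb}\geq\lim_i\sum_{j=0}^{k_1}|\omega_{\varphi_i}(P_{-vp^j})|=\sum_{j=0}^{k_1}|\sigma_j|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem A]
By \eqref{weights} and \eqref{limit}, we have $\sigma_j=(-1)^j\theta_j\sigma_0$, where $\theta_0=1$ and
$$\frac{\theta_{j+1}}{\theta_j}=\frac{\{k_2+j+1\}\{k_1+k_2+j\}\,[2k_2+j]\,[k_1-j]}{\{k_2+j\}\{k_2-k_1+j+1\}\,[j+1]\,[k_1+2k_2+j+1]}\qquad(0\leq j<k_1).$$
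Let $\theta_+$ and $\theta_-$ be the sums of the $\theta_j$ over even and odd indices $j\leq k_1$. By \eqref{total} and Theorem \ref{variation},
$$\Lambda_q(G)=\frac{\theta_++\theta_-}{|\theta_+-\theta_-|}.$$
We evaluate this using $[k]\{k'\}=[k+k']+[k-k']$ and $\{k\}\{k'\}=\{k+k'\}+\{k-k'\}$.

For $\mathrm{Sp}(n,1)$, we have $(k_1,k_2)=(1,n-1)$, so $\theta_+=1$ and
$$\theta_-=\frac{[n-1]\{n\}}{[n]\{n-1\}}=\frac{[2n-1]-1}{[2n-1]+1}.$$
Hence $\Lambda_q(G)=[2n-1]$.

For $F_{4(-20)}$, we have $(k_1,k_2)=(3,2)$, and
$$\theta_1=\frac{\{3\}\{5\}[3]}{2\{2\}\{4\}},\qquad\theta_2=\frac{\{5\}\{6\}[3][5]}{2\{1\}\{2\}[9]},\qquad\theta_3=\theta_1\frac{\{6\}\{7\}}{\{1\}\{2\}[9]}.$$
Expanding both sides, one checks that
\begin{gather*}
2\{1\}\{2\}[9]+\{5\}\{6\}[3][5]=\{3\}\big([7][9]+[3]\big),\\
\{5\}[3]\big(\{1\}\{2\}[9]+\{6\}\{7\}\big)=\{2\}\{4\}\big([7][9]-[3]\big).
\end{gather*}
Therefore
$$\theta_\pm=\frac{\{3\}\big([7][9]\pm[3]\big)}{2\{1\}\{2\}[9]},$$
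and $\Lambda_q(G)=[7][9]/[3]$.
\end{proof}

As $q\to1$, the two values tend to $2n-1$ and $21$, in agreement with \cite{CH}. The classical theorem has not been used in the proof.

\section{Inclusions of $\mathrm{II}_1$ factors}

It remains to transfer the computation to subfactors. Let $\mathcal T\subset\mathcal S$ be a quasi-regular inclusion of $\mathrm{II}_1$ factors. Following \cite{PV}, consider nets of normal $\mathcal T$-bimodular maps $\psi_i:\mathcal S\to\mathcal S$ which converge to the identity pointwise in $\|\cdot\|_2$, and such that the range of each $\psi_i$ lies in a $\mathcal T$-subbimodule of finite index. The constant $\Lambda(\mathcal S,\mathcal T)$ is the infimum of $\sup_i\|\psi_i\|_{\cb}$ over all such nets.

We use the existence of a factor $\mathcal P$ with separable predual, and of an action $\delta:\mathcal P\to L^\infty(U_q)\,\bar\otimes\,\mathcal P$, with the following properties.
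\begin{enumerate}[label=(\alph*)]
\item The fixed point algebra $\mathcal T$ is a $\mathrm{II}_1$ factor, and $\mathcal T'\cap\mathcal P=\mathbb C$.
\item The multiplicity space of $V_\mu$ in $L^2(\mathcal P)$ is an irreducible $\mathcal T$-bimodule $X_\mu$ of finite index, and the $X_\mu$ are pairwise non-isomorphic.
\item There is a normal unital embedding $\iota:L^\infty(U_q)\to\mathcal P\,\bar\otimes\,B(\ell^2)$ such that $(\delta\otimes\id)\iota=(\id\otimes\iota)\Delta$.
\end{enumerate}
To obtain (a) and (b), one realizes the representation category of $U_q$ by bimodules over a $\mathrm{II}_1$ factor \cite{BHP}, and takes for $\mathcal P$ the realization \cite{JP} of the algebra $\mathcal O_q(U)$. Property (c) holds because a minimal action of a compact quantum group with infinite fixed point algebra is a dual action, when the preduals are separable \cite[\S6]{Vaes}.

We consider the intermediate algebra associated with the coideal $\mathcal N$, as in \cite{ILP}:
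$$\mathcal S=\{z\in\mathcal P:\delta(z)\in\mathcal N\,\bar\otimes\,\mathcal P\}.$$

\begin{theorem}\label{inclusion}
The inclusion $\mathcal T\subset\mathcal S$ is an irreducible quasi-regular inclusion of $\mathrm{II}_1$ factors, and $\Lambda(\mathcal S,\mathcal T)=\Lambda_q(G)$.
\end{theorem}

\begin{proof}
Irreducibility follows from (a). Let $\phi$ be the faithful normal state on $\mathcal S$ obtained by composing $(h\otimes\id)\delta$ with the trace of $\mathcal T$. Put
$$\mathcal S_l=\{z\in\mathcal P:\delta(z)\in B_l\otimes\mathcal P\}.$$
The spectral projections of $\delta$ map $\mathcal S$ onto the $\mathcal S_l$. By (K2) and (b), $L^2(\mathcal S,\phi)$ is the direct sum of the closures of the $\mathcal S_l$, and the closure of $\mathcal S_l$ is a single copy of $X_{l\lambda}$. In particular, the inclusion is quasi-regular.

The algebra $\mathcal T$ lies in the centralizer of $\phi$, so the modular operator is $\mathcal T$-bimodular. It therefore acts on $\mathcal S_l$ by a scalar $c_l>0$, that is, $\phi(zz^*)=c_l\phi(z^*z)$ for $z\in\mathcal S_l$. Since $\mathcal S_l^*=\mathcal S_l$, we get $c_l=1$. Thus $\phi$ is a trace, and $\mathcal S$ is a $\mathrm{II}_1$ factor.

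Let $\psi$ be a normal $\mathcal T$-bimodular map on $\mathcal S$. A finite Pimsner--Popa basis of $\mathcal S_l$ and its image under $\psi$ satisfy the same intertwining relations with $\mathcal T$. Because $L^2(\mathcal S)$ is multiplicity free, $\psi$ acts on $\mathcal S_l$ by a scalar $\varphi(l)$. The range of $\psi$ lies in a bimodule of finite index exactly when $\varphi$ is finitely supported.

Conversely, every finitely supported $\varphi$ arises in this way, from the map
$$\psi_\varphi=(\omega_\varphi\otimes\id)\delta|_{\mathcal S}.$$
This formula shows that $\|\psi_\varphi\|_{\cb}\leq\|\omega_\varphi\|$. On the other hand, the embedding $\iota$ of (c) maps $\mathcal N$ into $\mathcal S\,\bar\otimes\,B(\ell^2)$, and $(\psi_\varphi\otimes\id)\iota=\iota M_\varphi$ on $\mathcal N$. By Proposition \ref{cbnorm}, we conclude that $\|\psi_\varphi\|_{\cb}=\|M_\varphi\|_{\cb}$.

Finally, a bounded net $(\psi_{\varphi_i})$ converges to the identity pointwise in $\|\cdot\|_2$ if and only if $\varphi_i$ converges to $1$ pointwise. The two constants are therefore equal.
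\end{proof}

\begin{proof}[Proof of Theorem B]
Given $c>3$, choose $q\in(0,1)$ such that $q^2+1+q^{-2}=c$. Apply Theorem \ref{inclusion} and Theorem A to $G=\mathrm{Sp}(2,1)$.
\end{proof}

\end{document}
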